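\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[theorem]{Remark}

\title[Regularity in Codimension Two]{The Eisenbud--Goto Conjecture for Smooth Varieties of Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Eisenbud--Goto regularity conjecture for smooth complex varieties of codimension two and arbitrary dimension: a nondegenerate variety $X\subset\PP^n$ of this kind, of degree $d$, is $(d-1)$-regular. For $n\ge8$ we obtain the sharp bound $\reg X\le\frac d2+1$, with equality exactly for complete intersections lying on a quadric. If $n\ge6$ and $X$ is not a complete intersection, we show that $\reg X<20d/(n-2)^2+3d^{2/3}$. The proofs rest on a lower bound for the degrees of quotients of a rank two bundle on $\PP^n$ along arbitrary curves.
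\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1984, D.~Eisenbud and S.~Goto \cite{EG} conjectured that the Castelnuovo--Mumford regularity of a nondegenerate irreducible variety $X\subset\PP^n$ of degree $d$ satisfies
\begin{equation}\label{EG}
\reg X\le d-\codim X+1.
\end{equation}
For smooth space curves this goes back to G.~Castelnuovo \cite{Ca} in 1893, and for all integral curves it was proved in 1983 by L.~Gruson, R.~Lazarsfeld and C.~Peskine \cite{GLP}. In 1987 R.~Lazarsfeld \cite{L87} proved it for smooth surfaces, and in 1999 S.~Kwak \cite{K99} proved it for smooth threefolds in $\PP^5$. In 2018 J.~McCullough and I.~Peeva \cite{MP} found singular counterexamples, and J.~Choe \cite{Cho} later found singular counterexamples of codimension two. No smooth counterexample is known.

Here we consider smooth varieties of codimension two, for which \eqref{EG} reads $\reg X\le d-1$. The results just quoted cover $n\le5$. For $n\ge6$, the best earlier estimates known to us are of two kinds. Generic projections give bounds of the form $d+C$, with a constant $C$ depending on the dimension (S.~Kwak \cite{K98,K00}). In all dimensions at once, A.~Bertram, L.~Ein and R.~Lazarsfeld \cite{BEL} obtained the bound $2d-1$ in 1991, and A.~Noma \cite{No} lowered it to $2d-3$ in 2018.

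R.~Hartshorne \cite{H74} conjectured in 1974 that for $n\ge7$ every smooth $X$ of codimension two is a complete intersection. This would imply \eqref{EG} in that range, but it is known only under restrictions on the numerical invariants of $X$ (see, for example, Z.~Ran \cite{Ran} and A.~Holme and M.~Schneider \cite{HS}). Our results neither use nor prove Hartshorne's conjecture.

Our first result settles the regularity conjecture for smooth varieties of codimension two (see Theorem \ref{thm EG}).

\begin{mainthm}\label{A}
Let $X\subset\PP^n$, $n\ge3$, be a smooth irreducible nondegenerate variety of codimension two and degree $d$. Then $\reg X\le d-1$. For $n\ge6$, equality holds only for the complete intersection of two quadrics.
\end{mainthm}

A complete intersection of type $(2,\frac d2)$ has regularity $\frac d2+1$. Our second result shows that for $n\ge8$ this is the maximal value, as Hartshorne's conjecture predicts (see Theorem \ref{thm sharp}).

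\begin{mainthm}\label{B}
In the situation of Theorem \ref{A}, let $n\ge8$. Then $\reg X\le\frac d2+1$. Equality holds if and only if $X$ is the complete intersection of a quadric and a hypersurface of degree $\frac d2$.
\end{mainthm}

We do not know whether Theorem \ref{B} holds for $n=6,7$.

For varieties other than complete intersections, the coefficient of $d$ in our estimate tends to zero as $n$ grows (see Theorem \ref{thm asympt}). For $n\ge6$ put
\begin{equation}\label{kappa}
\kappa_n=8\sin^2\frac{\pi}{4\lfloor n/2\rfloor-2}<\frac{20}{(n-2)^2},
\qquad
\varepsilon_n=\frac{n-2}{2n-6}\le\frac23 .
\end{equation}

\begin{mainthm}\label{C}
In the situation of Theorem \ref{A}, let $n\ge6$, and suppose that $X$ is not a complete intersection. Then:\\
(i) $\reg X<\kappa_nd+3d^{\varepsilon_n}$;\\
(ii) a line not contained in $X$ meets $X$ in a scheme of length less than $\frac12\kappa_nd+\frac32d^{\varepsilon_n}+1$.
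\end{mainthm}

For $n\ge6$ the variety $X$ is the zero scheme of a section of a rank two bundle. By the method of \cite{BEL}, it is enough to know how negative this bundle can be on a curve. We bound this negativity by computing the second Chern class with respect to two destabilizing subsheaves. One lives on the cone over the curve, and the other on the blow-up of a point of the curve. Estimates of this type for jumping lines go back to R.~Hartshorne \cite{H80} and M.-C.~Chang \cite{Ch}.

The resulting inequality is combined with the positivity of the Segre classes of the twisted normal bundle of $X$. This use of Segre classes is due to M.~Schneider (see \cite{HS}). We refine it by means of the differential of an equation of least degree, a device of G.~Ellingsrud and C.~Peskine \cite{EP} that was also used by Ph.~Ellia, D.~Franco and L.~Gruson \cite{EFG}.

The paper is arranged as follows. Section 2 collects the known results that we use. Section 3 contains the main estimate, Theorem \ref{thm curves}, which holds for any rank two bundle on $\PP^n$. In Section 4 we apply it to the bundle attached to $X$ and bound $\reg X$ in terms of Chern classes. In Section 5 we deduce Theorems \ref{A}--\ref{C}.

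\subsection*{Notation}
\begin{center}
\begin{tabular}{rl}
$\mathbb C$ & base field\\
$X$ & smooth irreducible nondegenerate subvariety of $\PP^n$\\
 & of codimension two\\
$d$, $k=n-2$ & degree and dimension of $X$\\
$\II_X$, $N_X$ & ideal sheaf and normal bundle of $X$\\
$H$ & hyperplane class of $\PP^n$, and its pull-backs\\
$F$ & vector bundle of rank two on $\PP^n$\\
$a$, $b$ & the Chern classes $c_1(F)$, $c_2(F)$, viewed as integers\\
$q(t)$ & the polynomial $t^2-at+b$, so that $q(t)=c_2(F(-t))$\\
$\nu(t)$ & the Newton map $t-q(t)/q'(t)$, where $q'(t)=2t-a$
\end{tabular}
\end{center}

\section{Preliminaries}

The \emph{regularity} $\reg X$ is the least integer $m$ such that $H^i(\II_X(m-i))=0$ for all $i\ge1$. If $X$ is a complete intersection of type $(d_1,d_2)$, then the Koszul resolution gives
\begin{equation}\label{reg ci}
\reg X=d_1+d_2-1 .
\end{equation}

\begin{proposition}\label{serre}
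Let $n\ge6$. There is a rank two bundle $F$ on $\PP^n$ with an exact triple
\begin{equation}\label{triple}
0\to\OO_{\PP^n}(-1)\to F\to\II_X(a+1)\to0 .
\end{equation}
The restriction $F|_X\cong N_X(-1)$ is globally generated, and
\begin{equation}\label{d and K}
d=a+b+1,\qquad \omega_X\cong\OO_X(a+1-n).
\end{equation}
If $F$ is a direct sum of line bundles, then $X$ is a complete intersection.
\end{proposition}

\begin{proof}
By the Barth--Larsen theorem \cite{La}, the restriction $\Pic\PP^n\to\Pic X$ is an isomorphism for $n\ge6$. So $\det N_X\cong\OO_X(c)$ for some integer $c$. By Serre's construction \cite[Ch.~I, Thm.~5.1.1]{OSS}, $X$ is the zero scheme of a section of a rank two bundle $E$ with $c_1(E)=c$, $c_2(E)=d$ and $E|_X\cong N_X$.

Put $F=E(-1)$. Then $a=c-2$ and $b=d-c+1$. The triple \eqref{triple} is the twisted Koszul complex of the section, and the formula for $\omega_X$ is adjunction. The bundle $N_X(-1)$ is a quotient of the globally generated bundle $T_{\PP^n}(-1)|_X$. The last assertion is clear.
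\end{proof}

A rank two bundle $F$ on $\PP^n$ is \emph{stable} if $H^0(F(-j))=0$ for all integers $j\ge\frac a2$.

\begin{proposition}[Schwarzenberger, Barth \cite{Ba}]\label{barth}
If $F$ is a stable rank two bundle on $\PP^n$, $n\ge2$, then $a^2<4b$.
\end{proposition}

\begin{proposition}[{Kawamata--Viehweg, see \cite[Thm.~4.3.1]{PAG}}]\label{KV}
If $L$ is a nef and big line bundle on a smooth projective variety $Y$, then $H^i(\omega_Y\otimes L)=0$ for $i\ge1$.
\end{proposition}

We will use the following standard construction twice. Let $Y\to S$ be the projectivization of a rank two bundle on a smooth projective variety $S$, and let $G$ be a rank two bundle on $Y$. A line subbundle of $G$ on the generic fibre extends to a saturated subsheaf $A\subset G$ of rank one. The sheaf $A$ is reflexive, hence invertible. Since $A$ is saturated, the zero scheme $W$ of the map $A\to G$ is empty or has pure codimension two, and
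\begin{equation}\label{class W}
[W]=c_2(G\otimes A^{-1})=c_2(G)-c_1(G)\cdot A+A^2 .
\end{equation}

\section{Quotients of rank two bundles on $\PP^n$ along curves}

In this section $F$ is an arbitrary rank two bundle on $\PP^n$, $n\ge2$.

\begin{theorem}\label{thm curves}
Let $p$ be an integer with $H^0(F(-p-1))=0$, and let $r$ be a real number such that
$$
r>\frac a2,\qquad q(r)>0,\qquad \nu(r)\ge p .
$$
Let $\varphi\colon C\to\PP^n$ be a nonconstant morphism from a smooth irreducible projective curve, and put $\gamma=\deg\varphi^*\OO(1)$. Then every invertible quotient $L$ of $\varphi^*F$ satisfies
$$
\deg L\ge\bigl(a-r-q(r)\bigr)\gamma .
$$
\end{theorem}

The proof needs two lemmas. For a line $l\subset\PP^n$, write
$$
F|_l\cong\OO_l(\alpha_l)\oplus\OO_l(a-\alpha_l),\qquad \alpha_l\ge\frac a2 .
$$
For a point $x\in\PP^n$, let $\alpha(x)$ be the minimum of $\alpha_l$ over the lines through $x$. By semicontinuity, it is attained on a general line through $x$.

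\begin{lemma}\label{point}
Let $H^0(F(-p-1))=0$ and $x\in\PP^n$. If $\alpha(x)>\frac a2$, then $\nu(\alpha(x))\le p$.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha(x)$. Let $g\colon Y\to\PP^n$ be the blow-up of $x$. It is a $\PP^1$-bundle over $\PP^{n-1}$, whose fibres are the lines through $x$. Let $M$ be the pull-back of the hyperplane class of $\PP^{n-1}$. The classes $H$ and $M$ form a basis of $\Pic Y$, and
$$
H^2M^{n-2}=HM^{n-1}=1,\qquad M^n=0 .
$$
Extend the subbundle $\OO(\alpha)$ on the generic fibre to a saturated subsheaf $A\subset g^*F$. Its class is $\alpha H-\beta M$ for some integer $\beta$. Since $M$ is nef, \eqref{class W} gives
$$
0\le[W]\cdot M^{n-2}=b-a(\alpha-\beta)+\alpha^2-2\alpha\beta=q(\alpha)-\beta q'(\alpha).
$$
As $q'(\alpha)>0$, this means that $\nu(\alpha)\le\alpha-\beta$.

On $\PP^n\smallsetminus\{x\}$ the sheaf $A$ is isomorphic to $\OO(\alpha-\beta)$. So $F(\beta-\alpha)$ has a nonzero section there, and this section extends across $x$. Hence $\alpha-\beta\le p$.
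\end{proof}

\begin{lemma}\label{cone}
Let $\varphi$, $\gamma$ and $L$ be as in Theorem \ref{thm curves}, and let $x\in\varphi(C)$. There is an integer $\alpha$ with $\frac a2\le\alpha\le\alpha(x)$ such that
$$
\deg L\ge\bigl(a-\alpha-q(\alpha)\bigr)\gamma .
$$
\end{lemma}

\begin{proof}
Choose a point $v\notin\varphi(C)$ such that the line $l$ through $v$ and $x$ has $\alpha_l=\alpha(x)$. Let $\Sigma\to C$ be the ruled surface whose fibre over $y\in C$ is the line through $v$ and $\varphi(y)$, and let $g\colon\Sigma\to\PP^n$ be the natural map. The surface $\Sigma$ has two disjoint sections: $C_0$, which $g$ contracts to $v$, and $C_\infty$, on which $g$ coincides with $\varphi$.

Let $f$ be the class of a fibre. The classes $f$ and $C_0$ generate the numerical Picard group of $\Sigma$, and $H$ and $C_\infty$ have the same intersection numbers with them. Thus $H\equiv C_\infty$, and
$$
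H\cdot f=1,\qquad H\cdot C_0=0,\qquad H^2=H\cdot C_\infty=\gamma .
$$

Let $(\alpha,a-\alpha)$, with $\alpha\ge\frac a2$, be the splitting type of $g^*F$ on the generic fibre. One of the fibres is $l$, so $\alpha\le\alpha(x)$ by semicontinuity. Identify $C_\infty$ with $C$ and put $K=\ker(\varphi^*F\to L)$.

Choose a subbundle $\OO(\alpha)$ of $g^*F$ on the generic fibre as follows. If $\alpha>\frac a2$, there is only one. If $\alpha=\frac a2$, the bundle on the generic fibre is $\OO(\alpha)^{\oplus2}$, and we take the subbundle that agrees with $K$ at the generic point of $C_\infty$. Extend it to a saturated subsheaf $A\subset g^*F$, and write $A\equiv\alpha H-\beta f$. By \eqref{class W}, the finite zero scheme $W$ of $A\to g^*F$ has length
\begin{equation}\label{length}
w=\gamma q(\alpha)-\beta(2\alpha-a)\ge0 .
\end{equation}
Since $W$ is finite, $A|_{C_0}$ maps nontrivially to the trivial bundle $g^*F|_{C_0}$. Therefore $\beta=-A\cdot C_0\ge0$.

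Suppose first that the composition $A|_{C_\infty}\to\varphi^*F\to L$ is zero. Then we get a nonzero map $A|_{C_\infty}\to K$, whose zero scheme is $W\cap C_\infty$. Hence
$$
(a\gamma-\deg L)-(\alpha\gamma-\beta)=\deg K-A\cdot C_\infty\le w\le\gamma q(\alpha).
$$
As $\beta\ge0$, the required inequality follows.

Suppose now that this composition is nonzero. By the choice of $A$, we then have $2\alpha-a\ge1$. So \eqref{length} gives $\beta\le\gamma q(\alpha)$, and
$$
\deg L\ge A\cdot C_\infty=\alpha\gamma-\beta\ge\bigl(\alpha-q(\alpha)\bigr)\gamma\ge\bigl(a-\alpha-q(\alpha)\bigr)\gamma .
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm curves}]
On $[r,\infty)$ both $q$ and $q'$ are positive, so $\nu'=2q/(q')^2>0$ there. If $\alpha(x)>r$ for some point $x$, then $\nu(\alpha(x))>\nu(r)\ge p$, contrary to Lemma \ref{point}. Thus $\alpha(x)\le r$ for all $x$. The function $t+q(t)$ increases on $[\frac a2,\infty)$, so the theorem follows from Lemma \ref{cone}.
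\end{proof}

\begin{remark}
Both lemmas are sharp. Equality holds in Lemma \ref{point} for $F=T_{\PP^2}(-1)$ and $p=0$. It holds in Lemma \ref{cone} for the quotient of degree $-1$ of a null correlation bundle on a jumping line.
\end{remark}

\section{Segre classes of the normal bundle and the regularity of $X$}

Throughout this section $n\ge6$, the variety $X$ is not a complete intersection, and $F$ is the bundle of Proposition \ref{serre}.

\subsection{Inequalities for the Segre classes}
Let $p$ be the least nonnegative integer with $H^0(F(-p-1))=0$. Let $\lambda_1,\lambda_2$ be the complex roots of $q$, and put
$$
s_i=\lambda_1^i+\lambda_1^{i-1}\lambda_2+\dots+\lambda_2^i .
$$
These are integers, with $s_0=1$, $s_1=a$ and $s_{i+1}=as_i-bs_{i-1}$.

\begin{lemma}\label{segre}
For $1\le i\le k$ we have $s_i\ge ps_{i-1}\ge0$.
\end{lemma}

\begin{proof}
Let $\xi$ be the tautological class on the bundle $\PP(F|_X)$ of one-dimensional quotients of $F|_X$. It is nef, because $F|_X$ is globally generated. The relation $\xi^2=aH\xi-bH^2$ gives $\xi^{i+1}H^{k-i}=ds_i$ for $0\le i\le k$. So $s_i\ge0$, which proves the lemma when $p=0$.

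Let $p\ge1$, and choose $0\ne\tau\in H^0(F(-p))$. By \eqref{triple},
$$
H^0(F(-j))\cong H^0(\II_X(a+1-j))\quad\text{for all } j\ge0 .
$$
Thus $\tau$ corresponds to a nonzero form $h$ of degree $a+1-p$ vanishing on $X$, and no nonzero form of degree $a-p$ vanishes on $X$.

Restricting \eqref{triple} to $X$ gives an isomorphism $F|_X\cong(\II_X/\II_X^2)(a+1)$, which sends $\tau|_X$ to the class of $h$. If $\tau|_X$ were zero, then all partial derivatives of $h$ would vanish on $X$. They have degree $a-p$ and are not all zero, so this is impossible. Hence $\tau|_X\neq0$, and the class $\xi-pH$ is effective. Therefore
$$
d(s_i-ps_{i-1})=(\xi-pH)\,\xi^{i}H^{k-i}\ge0 ,
$$
as required.
\end{proof}

\begin{lemma}\label{cases}
One of the following two cases occurs.\\
(I) $a^2<4b$, and $\lambda_{1,2}=\sqrt b\,e^{\pm\sqrt{-1}\,\theta}$ with $0<\theta\le\frac{\pi}{k+1}$.\\
(II) $a^2\ge4b$, $q(p)\ge1$, and, after numbering the roots suitably, $p>\lambda_1\ge\lambda_2>0$.\\
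In both cases $b\ge1$, and $s_i>0$ for $0\le i\le k-1$.
\end{lemma}

\begin{proof}
Note that $a=s_1\ge0$. If $a^2<4b$, the roots have the stated form with $0<\theta\le\frac\pi2$, and
\begin{equation}\label{sine}
s_i=b^{i/2}\,\frac{\sin(i+1)\theta}{\sin\theta}.
\end{equation}
If $(k+1)\theta>\pi$, take the least $i$ with $(i+1)\theta>\pi$. Then $i\le k$ and $s_i<0$, contrary to Lemma \ref{segre}. This gives (I).

If $a^2\ge4b$, then $F$ is not stable by Proposition \ref{barth}. Hence $p\ge\frac a2$, and $F(-p)$ has a nonzero section. This section vanishes on no divisor, since $H^0(F(-p-1))=0$. It does vanish somewhere, for otherwise $F$ would be an extension of line bundles and would split. So its zero scheme has codimension two and degree $q(p)\ge1$. Together with $p\ge\frac a2$, this gives $p>\lambda_1\ge\lambda_2$. Finally, $p\le s_1=\lambda_1+\lambda_2$ by Lemma \ref{segre}, so $\lambda_2>0$. This gives (II).

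The last assertion is immediate in both cases.
\end{proof}

By Lemmas \ref{segre} and \ref{cases}, the ratios $r_i=s_i/s_{i-1}$ are defined for $1\le i\le k$, and
\begin{equation}\label{p le r}
p\le r_i .
\end{equation}
We write $q_i=q(r_i)$ and $q_i'=q'(r_i)=2r_i-a$. The link with Theorem \ref{thm curves} is that the Newton map doubles the index of $r_i$.

\begin{lemma}\label{newton}
For $1\le i\le k$ we have $q_i=b^i/s_{i-1}^2>0$. For $1\le j\le\frac k2$ we have
$$
q_j'=\frac{s_{2j-1}}{s_{j-1}^2}>0,\qquad \nu(r_j)=r_{2j}.
$$
\end{lemma}

\begin{proof}
From $s_i=\lambda_1s_{i-1}+\lambda_2^i=\lambda_2s_{i-1}+\lambda_1^i$ we get
\begin{equation}\label{r minus lambda}
r_i-\lambda_1=\frac{\lambda_2^i}{s_{i-1}},\qquad r_i-\lambda_2=\frac{\lambda_1^i}{s_{i-1}} .
\end{equation}
The product of these two numbers is $q_i$, and their sum is $q_i'$. Since $s_{2j-1}=(\lambda_1^j+\lambda_2^j)s_{j-1}$, this proves the first two formulas. Consequently
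$$
\nu(r_j)-\lambda_1=\frac{\lambda_2^j}{s_{j-1}}-\frac{\lambda_1^j\lambda_2^j}{s_{2j-1}}=\frac{\lambda_2^{2j}}{s_{2j-1}}=r_{2j}-\lambda_1 ,
$$
which is the third.
\end{proof}

\subsection{A nef divisor on the blow-up of $X$}
Let $\sigma\colon B\to\PP^n$ be the blow-up of $X$, and let $D$ be its exceptional divisor.

\begin{theorem}\label{thm nef}
Let $j$ be an integer with $1\le j\le\frac k2$, and put $t_j=1+r_j+q_j$. Then:\\
(i) the $\mathbb Q$-divisor $t_jH-D$ is nef;\\
(ii) $\reg X\le\max\{a+1,\ 2t_j+1-n\}$, where
$$
2t_j+1-n=a+3-n+q_j'+2q_j .
$$
\end{theorem}

\begin{proof}
(i) By Lemma \ref{newton} and \eqref{p le r}, we have $r_j>\frac a2$, $q(r_j)>0$ and $\nu(r_j)=r_{2j}\ge p$. So Theorem \ref{thm curves} applies with $r=r_j$.

By \eqref{triple}, the line bundle $\OO_B((a+1)H-D)$ is a quotient of $\sigma^*F$. Let $\Gamma\subset B$ be an irreducible curve. If $\sigma$ does not contract $\Gamma$, then Theorem \ref{thm curves}, applied to the normalization of $\Gamma$, gives
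$$
\bigl((a+1)H-D\bigr)\cdot\Gamma\ge(a-r_j-q_j)\,H\cdot\Gamma ,
$$
that is, $(t_jH-D)\cdot\Gamma\ge0$. If $\sigma$ contracts $\Gamma$, then $H\cdot\Gamma=0$ and $-D\cdot\Gamma>0$.

(ii) Here we follow \cite{BEL}. We have $K_B=-(n+1)H+D$, so
$$
mH-D=K_B+2(t_jH-D)+(m+n+1-2t_j)H .
$$
Moreover, $\sigma_*\OO_B(-D)=\II_X$ and $R^i\sigma_*\OO_B(-D)=0$ for $i\ge1$. Since $H$ is nef and big on $B$, part (i) and Proposition \ref{KV} give
\begin{equation}\label{H1}
H^1(\II_X(m))=0\quad\text{for all integers } m>2t_j-n-1 .
\end{equation}

Put $R=\max\{a+1,\ \lfloor2t_j\rfloor+1-n\}$. Then $H^1(\II_X(R-1))=0$ by \eqref{H1}. For $2\le i\le n-1$ we have $R-i>a+1-n$, so \eqref{d and K} and Proposition \ref{KV} give
$$
H^i(\II_X(R-i))\cong H^{i-1}(\OO_X(R-i))=0 .
$$
Finally, $H^n(\II_X(R-n))\cong H^n(\OO_{\PP^n}(R-n))=0$, since $R\ge0$. Thus $\reg X\le R$.
\end{proof}

\section{Bounds for the regularity in terms of the degree}

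We now compare the estimate of Theorem \ref{thm nef} with $d=a+b+1$. Whenever $n\ge6$ and $X$ is not a complete intersection, we use the notation of Section 4 and the cases (I) and (II) of Lemma \ref{cases}.

\begin{lemma}\label{estimates}
Let $1\le j\le\frac k2$. In case (I),
$$
q_j=b\,\frac{\sin^2\theta}{\sin^2j\theta},\qquad q_j'<2\sqrt{q_j}.
$$
In case (II),
$$
q_j'\le q_j\le\frac b{j^2},\qquad a\le\frac bj,\qquad \lambda_1\le b^{\varepsilon_n}.
$$
\end{lemma}

\begin{proof}
In case (I), the formula for $q_j$ follows from Lemma \ref{newton} and \eqref{sine}. The inequality follows from the identity $(q')^2=4q+a^2-4b$.

Consider case (II). For $1\le i\le k$ we have $\frac a2\le p\le r_i$, so $1\le q(p)\le q_i$. By Lemma \ref{newton}, this says that
\begin{equation}\label{integrality}
s_{i-1}\le b^{i/2}.
\end{equation}
Taking $i=2j$, we get $q_j'/q_j=s_{2j-1}/b^j\le1$.

The inequality between the arithmetic and geometric means gives
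$$
s_{j-1}\ge j\,b^{(j-1)/2},\qquad
s_{2j-1}=a\sum_{l=0}^{j-1}\lambda_1^{2l}\lambda_2^{2(j-1-l)}\ge aj\,b^{j-1}.
$$
The first of these yields $q_j\le b/j^2$. The second, together with \eqref{integrality} for $i=2j$, yields $a\le b/j$.

Finally, \eqref{integrality} for $i=k$ gives $\lambda_1^{k-1}\le s_{k-1}\le b^{k/2}$, and $\varepsilon_n=\frac{k}{2k-2}$.
\end{proof}

\subsection{The Eisenbud--Goto bound}
For $n=3,4,5$, Theorem \ref{A} is proved in \cite{Ca,GLP}, \cite{L87} and \cite{K99}, respectively. The remaining cases are covered by the following theorem.

\begin{theorem}\label{thm EG}
Let $n\ge6$. Then $\reg X\le d-2$, unless $X$ is the complete intersection of two quadrics, in which case $\reg X=d-1=3$.
\end{theorem}

\begin{proof}
If $X$ is a complete intersection of type $(d_1,d_2)$, then $d_1,d_2\ge2$, and the statement follows from \eqref{reg ci}.

Otherwise $k\ge4$, and we apply Theorem \ref{thm nef} with $j=2$. Since $d-2=a+b-1$ and $n\ge6$, it is enough to prove that
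\begin{equation}\label{goal EG}
b\ge2,\qquad q_2'+2q_2\le b+2 .
\end{equation}

In case (I) we have $\theta\le\frac\pi5$, so $4b>a^2\ge4b\cos^2\frac\pi5>\frac52b$. For $b=1$ no integer $a$ satisfies these inequalities, so $b\ge2$. Further, $q_2=b^2/a^2<\frac25b$, and Lemma \ref{estimates} gives $q_2'<2\sqrt{q_2}\le\frac12q_2+2$. Hence
$$
q_2'+2q_2<\tfrac52q_2+2<b+2 .
$$

In case (II) we have $a\ge1$, and Lemma \ref{estimates} gives $b\ge2a\ge2$ and $q_2'+2q_2\le\frac34b$. So \eqref{goal EG} holds in both cases.
\end{proof}

\subsection{The sharp bound for $n\ge8$}

\begin{theorem}\label{thm sharp}
Let $n\ge8$. Then $\reg X\le\frac d2+1$, with equality if and only if $X$ is a complete intersection of type $(2,\frac d2)$.
\end{theorem}

\begin{proof}
For a complete intersection of type $(d_1,d_2)$, formula \eqref{reg ci} gives
$$
\tfrac d2+1-\reg X=\tfrac12(d_1-2)(d_2-2),
$$
which proves the statement in this case.

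Suppose that $X$ is not a complete intersection. We must show that $\reg X<\frac12(a+b+3)$. Since $k\ge6$, Theorem \ref{thm nef} applies with $j=3$. As $n\ge8$, it is enough to prove that
\begin{equation}\label{goal sharp}
a\le b,\qquad \frac a2+q_3'+2q_3<\frac b2+\frac{13}2 .
\end{equation}

In case (II), Lemma \ref{estimates} gives $a\le\frac b3$ and $q_3'+2q_3\le\frac b3$, so \eqref{goal sharp} holds.

In case (I), the polynomial $q$ is positive on $\mathbb R$. In particular $q(1)=1-a+b>0$, so $a\le b$. Put
$$
u=\frac b{s_2}=\frac1{4\cos^2\theta-1}.
$$
Since $0<\theta\le\frac\pi7$ and $4\cos^2\frac\pi7>3.24$, we have $\frac13<u<\frac9{20}$. From $s_3=as_2-ab$ we get $r_3=a(1-u)$, and therefore $q_3'=a(1-2u)$. By Lemma \ref{newton}, $q_3=u^2b$. Using $a<2\sqrt b$, we obtain
$$
\frac b2+\frac{13}2-\Bigl(\frac a2+q_3'+2q_3\Bigr)>\Bigl(\frac12-2u^2\Bigr)b-(3-4u)\sqrt b+\frac{13}2 .
$$
The right-hand side is a quadratic polynomial in $\sqrt b$ with positive leading coefficient. Its discriminant is $68u^2-24u-4$. This convex function of $u$ is negative at $u=\frac13$ and at $u=\frac9{20}$, hence also between them. So the right-hand side is positive, and \eqref{goal sharp} follows.
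\end{proof}

\subsection{Varieties that are not complete intersections}

\begin{theorem}\label{thm asympt}
Let $n\ge6$, and suppose that $X$ is not a complete intersection. Then
$$
\reg X<\kappa_nd+3d^{\varepsilon_n},
$$
and every line $l\not\subset X$ meets $X$ in a scheme of length less than $\frac12\kappa_nd+\frac32d^{\varepsilon_n}+1$.
\end{theorem}

\begin{proof}
Put $j=\lfloor k/2\rfloor\ge2$ and $\theta_0=\frac\pi{2j+1}$. By \eqref{kappa}, $\kappa_n=8\sin^2\frac{\theta_0}2$. We claim that
\begin{equation}\label{goal asympt}
q_j\le\tfrac12\kappa_nb,\qquad r_j\le\tfrac32b^{\varepsilon_n},\qquad a\le2b^{\varepsilon_n}.
\end{equation}

In case (I) we have $\theta\le\theta_0$. The function $x\cot x$ decreases on $(0,\pi)$, so $\sin\theta/\sin j\theta$ increases on $(0,\theta_0]$. Its value at $\theta_0$ is $2\sin\frac{\theta_0}2$. By Lemma \ref{estimates}, this proves the first inequality. Since $j\theta<\frac\pi2$, formula \eqref{sine} gives
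$$
r_j=\sqrt b\,(\cos\theta+\sin\theta\cot j\theta)\le\Bigl(1+\frac1j\Bigr)\sqrt b .
$$
Together with $a<2\sqrt b$ and $\sqrt b\le b^{\varepsilon_n}$, this proves the other two.

In case (II) we use the bound $\sin x\ge\frac{3x}\pi$ on $[0,\frac\pi6]$. It gives $2\sin\frac{\theta_0}2\ge\frac3{2j+1}\ge\frac1j$, so $q_j\le b/j^2\le\frac12\kappa_nb$. Since $s_{j-1}\ge j\lambda_2^{j-1}$, formula \eqref{r minus lambda} gives $r_j\le\lambda_1+\lambda_2/j\le\frac32\lambda_1$. Also $a\le2\lambda_1$, and $\lambda_1\le b^{\varepsilon_n}$ by Lemma \ref{estimates}. This proves \eqref{goal asympt}.

By \eqref{goal asympt},
$$
t_j\le\tfrac12\kappa_nb+\tfrac32b^{\varepsilon_n}+1,\qquad a+1\le3b^{\varepsilon_n}.
$$
Since $b<d$, Theorem \ref{thm nef}(ii) gives the bound for $\reg X$. Finally, the length of $l\cap X$ is the intersection number of $D$ with the strict transform of $l$. By Theorem \ref{thm nef}(i), it is at most $t_j$.
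\end{proof}

\end{document}
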